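\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cas}{Cas}
\setlist[enumerate]{label=\textup{(\alph*)}}

\begin{document}

\title[Stable singularities with bounded scalar curvature]{Stable singularities of Ricci flows with bounded scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

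\begin{abstract}
In infinitely many dimensions we construct a closed manifold and a non-empty $C^0$-open set of metrics on it, each of whose Ricci flows becomes singular in finite time with uniformly bounded scalar curvature. Hence the scalar curvature fails to detect singularities even for generic initial data. The singularities are modeled on a new Ricci-flat manifold, which approaches its asymptotic cone more slowly than $r^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}
Our main result is the following.

\begin{Theorem}\label{Thm:main}
For infinitely many $n$ there are a closed, simply connected manifold $M^n$, a complete Ricci-flat manifold $(B^n,g_B)$ and a non-empty set $\UU$ of smooth metrics on $M$, open in the $C^0$-topology, with the following property.

If $(g_t)_{t\in[0,T)}$ is the maximal Ricci flow starting from any $g_0\in\UU$, then
\[ T<\infty \qquad\text{and}\qquad \sup_{M\times[0,T)}|R|<\infty . \]
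Moreover, $\max_M|{\Rm}|(\cdot,t)\geq c\,(T-t)^{-40/19}$ for some $c>0$. If $t_i\nearrow T$ and $x_i$ maximizes $|{\Rm}|(\cdot,t_i)$, then a subsequence of $(M,|{\Rm}|(x_i,t_i)g_{t_i},x_i)$ converges smoothly to a rescaling of $(B,g_B)$.
\end{Theorem}

It was long conjectured that the scalar curvature of a closed Ricci flow is unbounded at every finite singular time. The corresponding statement for the Ricci curvature is true \cite{Ses}, and the conjecture holds for K\"ahler flows \cite{ZZh} and for Type I singularities \cite{EMT}. It motivated the heat kernel and distance estimates of Bamler and Zhang \cite{BZ1,BZ2} and the structure theory of \cite{Bam18}; see also \cite{Wan,BD}. Two recent preprints prove the conjecture in dimension four \cite{OA2} and disprove it in high dimensions \cite{OA1}.

The counterexamples in \cite{OA1} are doubly warped products constructed by Stolarski \cite{Sto19}. Their initial data are selected by a degree argument that removes a number of unstable modes. This left open the possibility that such singularities can always be perturbed away, which would be enough for most applications of the flow. Theorem \ref{Thm:main} rules this out.

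\begin{Corollary}
On the manifolds of Theorem \ref{Thm:main}, the metrics whose Ricci flow is immortal or has unbounded scalar curvature are not dense, even in the $C^0$-topology.
\end{Corollary}

By \cite[Corollary 1.2]{BZ2}, a scalar curvature bound forces the distance functions $d_t$ to converge to a pseudometric $d_T$. In our examples it is degenerate.

\begin{Corollary}\label{Cor:dist}
For each of the flows in Theorem \ref{Thm:main} there is a compact set $Z\subset M$, with more than one point, such that $d_T=0$ on $Z\times Z$ and $g_t$ converges smoothly on $M\setminus Z$.
\end{Corollary}

Our dimensions are large and sparse, and we make no claim about the other dimensions.

The idea of the proof is as follows. Suppose that the Lichnerowicz equation on a Ricci-flat cone has just one mode $r^{-\beta}\kappa$ that grows towards the tip, and that the cone has a smoothing which, at scale $a$, differs from it by about $a^\beta r^{-\beta}\kappa$. Under the linearized flow, a perturbation $v(r,t)r^{-\beta}\kappa$ evolves by a radial heat equation for $v$, and $v(0,t)$ plays the role of $a^\beta$. So the smoothing collapses when $v(0,t)$ changes sign, which is an open condition. Meanwhile $|{\Ric}|\approx r^{-\beta}$, so the equation $(\partial_t-\Delta)R=2|{\Ric}|^2$ keeps $R$ bounded if $\beta<1$.

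The main difficulty is to find such a cone; the cones of \cite{Sto19,OA1} have $\beta>2$. In section \ref{sec:link} we show that the cone over a finite quotient of a Stiefel manifold has the required spectrum, with $\beta\approx0.94$. In section \ref{sec:filling} we construct a stable smoothing. Sections \ref{sec:Liouville}--\ref{sec:proof} treat the flow, without any symmetry assumption.

Several ingredients come from earlier work. Blow-up driven by the modes of a cone goes back, for geometric flows, to Vel\'azquez \cite{Vel}. The stability of the first such regime for the corotational harmonic map flow was shown in \cite{GIN}. The weighted blow-up argument of section \ref{sec:Ric} follows the pattern of \cite{BK,Sto23}. A bound $|{\Ric}|\leq Cr^{-b}$ with $b<1$ is also the source of the scalar curvature bound in \cite{OA1}. Our smoothing has cohomogeneity one, like those of B\"ohm \cite{Boh}, and its construction uses the relation between Ricci flows and Ricci-flat metrics of large dimension, as in \cite[sec 6]{Per}. Section \ref{sec:rigidity} is in the spirit of \cite{CT}.

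We write $\LL h=\Delta h+2\Rm(h)$ for symmetric $2$-tensors, and $\Delta_L=\nabla^*\nabla+\ldots$ for the Lichnerowicz Laplacian. Thus $\LL=2E-\Delta_L$ if $\Ric=Eg$. A tensor is TT if it is trace-free and divergence-free.

\section{An Einstein manifold with one unstable direction}\label{sec:link}
Let $m=2^j$ be large. In this section and the next, $o(1)$ refers to $m\to\infty$, and constants are independent of $m$ unless we say otherwise.

Let $\mathcal E\subset O(m)$ be the $j$-fold tensor power of the dihedral group of order $8$. Its normalizer $\Gamma_1$ is the real Clifford group. We use the following facts from \cite[sec 2]{NRS}. The centralizer of $\mathcal E$ is $\{\pm1\}$. The quotient $\Gamma_1/\mathcal E$ is the full orthogonal group of the quadratic form $P\mapsto P^2$ on $\mathcal E/\{\pm1\}\cong\mathbb F_2^{2j}$. The generators listed there have determinant $1$ for $j\geq3$, so $\Gamma_1\subset SO(m)$.

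As $\log|\Gamma_1|=O(j^2)$, the prime number theorem provides a prime $q$ that does not divide $|\Gamma_1|$ and satisfies $\frac38m<q=(\frac38+o(1))m$. Set
\[ k=2q,\qquad \ell=k+1,\qquad d=m-\ell=(\tfrac14+o(1))m,\qquad W=\IR\oplus\IR^k. \]
Let $\Gamma_2\subset U(q)\subset SO(k)$ be the Heisenberg group of order $q^3$, which acts irreducibly on $\IR^k$. Denote by $V_k$ and $V_\ell$ the Stiefel manifolds of linear isometric embeddings of $\IR^k$ and $W$ into $\IR^m$. The group $O(m)\times O(k)$ acts on both, and hence so does $\Gamma=\Gamma_1\times\Gamma_2$.

\begin{Lemma}\label{Lem:group}
The group $\Gamma$ acts freely on $V_k$ and $V_\ell$. If a non-trivial irreducible representation of $SO(m)$ with highest weight $\lambda$ has a non-zero $\Gamma_1$-fixed vector, then $\sum|\lambda_i|\geq6$.
\end{Lemma}

\begin{proof}
The orders of $\Gamma_1$ and $\Gamma_2$ are coprime and $\Gamma_2$ acts freely. So it suffices to show that no $A\in\Gamma_1\setminus\{\pm1\}$ fixes a $k$-frame. For some $P\in\mathcal E$ the commutator $A\cdot PA^{-1}P^{-1}$ is a non-trivial element of $\mathcal E$, so its fixed space has codimension at least $m/2$. Hence the fixed space of $A$ has codimension at least $m/4>m-k$.

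The space $\IR^m\otimes\IR^m$ is the sum of the lines $\IR P$, $P\in\mathcal E/\{\pm1\}$, on which $\mathcal E$ acts by distinct characters. By Witt's theorem, $\Gamma_1$ permutes these lines in three orbits. So the commutant of $\Gamma_1$ has dimension three, and $\Gamma_1$ has the same invariants in $(\IR^m)^{\otimes4}$ as $SO(m)$. This excludes $\sum|\lambda_i|\in\{2,4\}$. Odd values are excluded since $-1\in\Gamma_1$.
\end{proof}

The tangent space of $V_\ell=SO(m)/SO(d)$ is
\[ \mathfrak m=(W\otimes\IR^d)\oplus\Lambda^2W=\IR^d\oplus\IR^k\oplus(\IR^k\otimes\IR^d)\oplus\Lambda^2\IR^k. \]
Let $n_1,\dots,n_4$ be the dimensions of the four summands and put $n=1+\sum n_i$. Let $Q_i$ be the restrictions of $Q(X,Y)=-\frac12\tr XY$ to the summands. The $O(m)\times O(k)$-invariant metrics are $\sum x_iQ_i$, and there are no invariant vector fields. By \cite[7.38]{Bes}, the Ricci eigenvalues $\sigma_i$ of such a metric are given by
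\begin{equation}\label{eq:Ric}
\begin{aligned}
2x_1\sigma_1&=2(d-1)+k\,\frac{x_1^2-(x_2-x_3)^2}{x_2x_3},\\
2x_2\sigma_2&=d\,\frac{x_2^2-(x_1-x_3)^2}{x_1x_3}+(k-1)\Big(2-\frac{x_4}{x_2}\Big),\\
2x_3\sigma_3&=2(d-1)+\frac{x_3^2-(x_1-x_2)^2}{x_1x_2}+(k-1)\Big(2-\frac{x_4}{x_3}\Big),\\
2x_4\sigma_4&=\frac{x_4^2}{x_2^2}+d\,\frac{x_4^2}{x_3^2}+k-2.
\end{aligned}
\end{equation}
Let $s=\frac32+o(1)$ be the larger root of $(m-1)s^2-2(m-2)s+\ell-2=0$. Then $(x_i)=(1,s,1,s)$ is one of Jensen's Einstein metrics \cite{Jen}. Its Einstein constant is $E=(\frac7{16}+o(1))m$.

Put $\xi=(x,y,w)=(x_1,x_2,x_4)/x_3$ and $f_i=\frac2mx_1\sigma_i$. By \eqref{eq:Ric}, the $f_i$ are functions of $\xi$ that are smooth up to $x=0$ and converge smoothly as $m\to\infty$. Note that
\begin{equation}\label{eq:line}
f_2=f_3=f_4=0\quad\text{and}\quad f_1=\tfrac2m(d-1)\qquad\text{on the line }\{x=0,\ y=1\}.
\end{equation}
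For $p\in\IR^4$ let
\[ V(\xi,p)=\big(x(p_3-p_1),\ y(p_3-p_2),\ w(p_3-p_4)\big),\qquad F_m(\xi)=V(\xi,f(\xi)). \]
Under Ricci flow, $\xi$ moves with velocity $\frac m{x_1}F_m(\xi)$. So at the Jensen point $\xi_*=(1,s,s)$, the matrix $m\,DF_m(\xi_*)$ represents $\LL$ on invariant tensors modulo the metric. We have $F_m\to F_\infty=xG$, where
\begin{align*}
G_1&=\Big(2-\frac{3w}4\Big)x-\frac12-\frac{3(x^2-(y-1)^2)}{4y},\\
G_2&=\Big(2-\frac{3w}4\Big)y-\frac{y^2-(x-1)^2}{4x}-\frac34\Big(2-\frac wy\Big),\\
G_3&=-\Big(w-\frac12\Big)\Big(w-\frac32\Big).
\end{align*}
The matrix
\begin{equation}\label{eq:Jac}
DF_\infty(1,\tfrac32,\tfrac32)=\begin{pmatrix}-1/8&3/4&-3/4\\ 9/16&-3/8&-5/8\\0&0&-1\end{pmatrix}
\end{equation}
has the eigenvalues $\frac14(-1\pm\sqrt7)$ and $-1$.

Let $\Sigma=V_\ell/\Gamma$, equipped with Jensen's metric rescaled so that $\Ric=n-2$.

\begin{Proposition}\label{Prop:link}
For large $m$ the following is true.
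\begin{enumerate}
\item All non-zero eigenvalues of $-\Delta$ on functions on $\Sigma$ exceed $2n$.
\item Every Killing field of $\Sigma$ is induced by an element of $\mathfrak{so}(k)$ that commutes with $\Gamma_2$.
\item On TT tensors, $\LL$ has a simple eigenvalue $\beta(n-2-\beta)$ with
\[ \beta=\tfrac47(\sqrt7-1)+o(1)=0.940\ldots+o(1), \]
and all other eigenvalues are negative. The eigentensor $\kappa$ is a linear combination of the $Q_i$ and is preserved by every isometry of $\Sigma$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We work on $V_\ell$ with the metric $(1,s,1,s)$. We decompose $\Gamma$-invariant symmetric tensors of rank $p\leq2$ into their $SO(m)$-isotypic components.

\emph{Non-trivial components.} The group $\widehat G=SO(m)\times SO(\ell)$ acts isometrically with isotropy group $\widehat K\cong SO(d)\times SO(\ell)$. The metric is naturally reductive (compare \cite{DZ}). It is induced by the indefinite invariant form $Q\oplus\frac s{1-s}Q$, which restricts to $Q\oplus\frac1{1-s}Q$ on the isotropy algebra. The Casimir operators of $\widehat G$ on sections and of $\widehat K$ on the fiber are therefore
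\[ \Cas_{\widehat G}=\Cas_m-\tfrac{s-1}s\Cas_\ell,\qquad \Cas_{\widehat K}=\Cas_d-(s-1)\Cas_\ell . \]
Here $\Cas_m=\sum_i\lambda_i(\lambda_i+m-2i)$ on the representation with highest weight $\lambda$.

Let $\overline\nabla=\nabla-\mathcal A$ be the canonical connection, where $\mathcal A$ is a $3$-form. Then $\overline\nabla^*\overline\nabla=\Cas_{\widehat G}-\Cas_{\widehat K}$. The curvature operator of $\nabla$ is the sum of that of $\overline\nabla$, of $\sum_a\mathcal A_{e_a}\otimes\mathcal A_{e_a}$, and of a $4$-form. On symmetric tensors, these three terms contribute $\Cas_{\widehat K}$, $\mathcal A^*\mathcal A$ and $0$ to $\Delta_L$. (See \cite[sec 2.4, Lemma 3.1]{Sch}. These identities are algebraic and do not use the sign of the invariant form.) Hence
\begin{equation}\label{eq:Cas}
\begin{aligned}
(\Delta_Lh,h)&=\|\overline\nabla h+\mathcal Ah\|^2+\|\mathcal Ah\|^2+(\Cas_{\widehat K}h,h)\\
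&\geq\tfrac12\|\overline\nabla h\|^2+(\Cas_{\widehat K}h,h)=\tfrac12\big((\Cas_{\widehat G}+\Cas_{\widehat K})h,h\big).
\end{aligned}
\end{equation}

Consider a component $U_\lambda\otimes(U_\lambda^*\otimes\Sym^p\mathfrak m)^{SO(d)}$ with $\lambda\neq0$, and let $c_\lambda$ be the value of $\Cas_m$ on it. By Lemma \ref{Lem:group} we may assume $\lambda_1+\dots+\lambda_6\geq6$, so $c_\lambda\geq6(m-12)$. By the branching rule, the highest weights $\mu$ of $SO(\ell)$ in $U_\lambda^*$ satisfy $\mu_i\leq\lambda_i$. So their Casimir eigenvalues are at most $c_\lambda-6d$. The highest weights $\mu'$ in $\Sym^p\mathfrak m$ satisfy $\sum\mu'_i\leq4$, so their Casimir eigenvalues are at most $4\ell+8$. On the tensor product, $\Cas_\ell$ exceeds the sum of these two bounds by at most $2\langle\mu,\mu'\rangle\leq8\sqrt{c_\lambda}$. Thus \eqref{eq:Cas} gives
\begin{align*}
2\Delta_L&\geq c_\lambda-\tfrac{s-1}s\big(c_\lambda-6d+4\ell+8+8\sqrt{c_\lambda}\big)-(s-1)(4\ell+8)\\
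&\geq\big(6-\tfrac52-\tfrac32-o(1)\big)m .
\end{align*}
So $\Delta_L\geq(\frac{16}7-o(1))E$ on all non-trivial components, and in particular $\LL<0$ there. This proves (a). Killing fields satisfy $\Delta_LX=2EX$, so they are $SO(m)$-invariant. They therefore lie in $(\Lambda^2W)^{\Gamma_2}\subset\Lambda^2\IR^k$, which proves (b).

\emph{The trivial component.} As a representation of $SO(\ell)$, the space of $SO(m)$-invariant symmetric $2$-tensors is
\[ \Sym^2W\oplus\Sym^2\Lambda^2W=2\,\IR\oplus2\Sym^2_0W\oplus\operatorname{Weyl}(W)\oplus\Lambda^4W . \]
The last two summands are eigenspaces of $\LL$, by Schur's lemma. They consist of vertical tensors for the fibration of $V_\ell$ over the Grassmannian, whose fibers $(SO(\ell),sQ)$ are totally geodesic. So for $h$ in one of them, $|\nabla h|^2-2\langle\Rm(h),h\rangle$ is at least the corresponding quantity on the fiber. The latter equals $s^{-1}(\frac12\Cas_\ell-(\ell-2))|h|^2$, where $\Cas_\ell$ is $4\ell-4$ or $4\ell-16$. Hence $\LL<0$ on both summands.

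The $O(k)$-fixed vectors in the other summands are the linear combinations of the $Q_i$. So the remaining eigenvalues can be read off from \eqref{eq:Jac}. The eigenvalue $-1$ has the eigenvector $(0,1,1)$, and belongs to the trace-free $SO(\ell)$-invariant tensor. Therefore, on trace-free tensors, $\LL$ is negative except on one copy of $\Sym_0^2W$. There it equals
\[ \big(\tfrac14(\sqrt7-1)+o(1)\big)m=\big(\tfrac47(\sqrt7-1)+o(1)\big)E. \]
As $\Gamma_2$ acts irreducibly on $\IR^k$, it fixes exactly one line in $\Sym^2_0W$. This line is spanned by a TT tensor $\kappa=\sum u_ix_iQ_i$ with $u_3=-u_1/k$ and $u_4=-2u_2/(k-1)$. By \eqref{eq:Jac}, $u_1$ and $u_2$ have the same sign. Since $n_1+n_2<n_3+n_4$, the tensors $\kappa$ and $-\kappa$ have different signatures, so no isometry exchanges them.
\end{proof}

\section{A stable Ricci-flat smoothing}\label{sec:filling}
Let $\CC=(0,\infty)\times\Sigma$, with the Ricci-flat metric $g_\CC=dr^2+r^2g_\Sigma$. From now on $\kappa$ also denotes the tensor $r^2\kappa$ on $\CC$, which has constant norm. Let
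\[ B=\{(X,v)\in V_k\times\IR^m: v\perp\operatorname{im}X\}/\Gamma . \]
This is a vector bundle of rank $d+1$ over $V_k/\Gamma$, and its sphere bundle is $\Sigma$.

\begin{Proposition}\label{Prop:B}
For large $m$ there is a complete Ricci-flat metric $g_B=dr^2+\sum x_i(r)Q_i$ on $B$, where $r$ is the distance from the zero section, with the following properties. For some $c_0\in\IR$,
\begin{equation}\label{eq:AC}
g_B=g_\CC+c_0r^{-\beta}\kappa+O(r^{-1})\qquad\text{as }r\to\infty,
\end{equation}
with the corresponding bounds on all derivatives. For some $c=c(m)>0$ and all compactly supported $h$,
\begin{equation}\label{eq:Hardy}
-\int_B\langle\LL h,h\rangle\geq c\int_B(1+r)^{-2}|h|^2 .
\end{equation}
\end{Proposition}

We will obtain $g_B$ by perturbing the following orbit.

\begin{Lemma}\label{Lem:orbit}
The field $F_\infty$ has an orbit $\xi_\infty(\theta)$, $\theta\in\IR$, in $\{x>0,\ w=\frac32\}$ that runs from $(1,\frac32,\frac32)$ to $(0,1,\frac32)$.
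\end{Lemma}

\begin{proof}
The plane $w=\frac32$ is invariant. On its part where $x>0$ and $y\geq1$ we have
\[ \partial_yG_1=\frac{3(x^2+y^2-1)}{4y^2}>0,\qquad\partial_xG_2=\frac{x^2+y^2-1}{4x^2}>0,\qquad G_2|_{y=1}=\frac x4>0 . \]
So along one branch of the unstable curve of $(1,\frac32)$, both $x$ and $y$ decrease for all time and $y>1$. This branch converges to a zero of $F_\infty$ in $[0,1)\times[1,\frac32)$.

On the arc $y=1+\frac12x^2$, $0<x<1$, we have
\[ 16yG_1=(x-1)(3x^3+10x^2-6x+8)<0,\qquad 32yG_2=x^2(x-1)(4+6x-x^2)<0 . \]
By monotonicity, $G_1<0$ below this arc and $G_2<0$ above it. So the limit has $x=0$. There $xG_2=\frac14(1-y^2)$, and hence $y=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:B}]
\emph{Step 1: The equations.} Let $L_i=x_i'/2x_i$ be the eigenvalues of the shape operator $L$ of the level sets of $r$. Let $\sigma=\sum n_i\sigma_i$ be their scalar curvature. The metric is Ricci-flat if and only if $L_i'+(\tr L)L_i=\sigma_i$ and $(\tr L)'=-|L|^2$. We will solve
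\begin{equation}\label{eq:ODE}
L_i'+HL_i=\sigma_i,\qquad H:=(\sigma+|L|^2)^{1/2}.
\end{equation}
Since $\sigma'=-2\sum n_i\sigma_iL_i$, this implies
\begin{equation}\label{eq:H}
H'=-|L|^2,\qquad(\tr L-H)'=-H(\tr L-H).
\end{equation}
So a solution is Ricci-flat as soon as $\tr L=H$.

Put $S=\sum n_if_i$ and $N=(2x_1S/m)^{1/2}$, so that $N^2\sigma=S^2$. Set $p_i=NL_i$, define $\theta$ by $dr=-\frac12N\,d\theta$, and denote $d/d\theta$ by a dot. Then $\dot x_i=-p_ix_i$, and \eqref{eq:ODE} becomes
\begin{equation}\label{eq:system}
\dot\xi=V(\xi,p),\qquad2\dot p=\Lambda p-Sf,
\end{equation}
where $\Lambda$ is the scalar
\[ \Lambda=\Big(S^2+\sum n_ip_i^2\Big)^{1/2}-2p_1+\frac1S\sum n_if_ip_i . \]
By \eqref{eq:Ric} and \eqref{eq:line}, on a small fixed neighborhood in $\{x\geq0\}$ of the closure of the orbit $\xi_\infty$ we have
\[ S\geq c(m+m^2x),\qquad\sum n_i|f_i|\leq CS,\qquad|f_3|+|f_4|\leq C(x+m^{-1}). \]
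If in addition $|p-f|\leq m^{-1/2}$, then it follows that
\begin{equation}\label{eq:Lambda}
\sum n_ip_i^2\leq CS,\qquad|\Lambda-S|\leq C .
\end{equation}

\emph{Step 2: A solution with $p\approx f$.} Let $\mathcal K$ be the set of continuous maps $e:\IR\to\IR^4$ that satisfy
\[ |e|\leq m^{-1/2},\qquad|e_i-e_3|\leq m^{-1/2}\exp(\theta/4),\qquad|e_i|\leq m^{-1/2}\exp(-\theta/3)\ \text{ for }i\geq2 . \]
It is closed and convex in the topology of locally uniform convergence. We claim that for $e\in\mathcal K$ the equation $\dot\xi=F_m(\xi)+V(\xi,e)$ has a solution, depending continuously on $e$, such that
\begin{equation}\label{eq:xi}
\sup|\xi-\xi_\infty|=o(1),\qquad|\xi-\xi_*|\leq C\exp(\theta/4),\qquad x+|y-1|\leq C\exp(-\theta/3).
\end{equation}

Fix a large number $\theta_0$. The eigenvalues of \eqref{eq:Jac} are negative or larger than $\frac14$. So on $(-\infty,-\theta_0]$ the Lyapunov--Perron integral equation is a contraction in the norm $\sup\exp(-\theta/4)|\xi-\xi_*|$. We solve it with the unstable coordinate at $-\theta_0$ equal to that of $\xi_\infty$, and then continue the solution forward. On $[-\theta_0,\theta_0]$ it stays $o(1)$-close to $\xi_\infty$. At $(0,1,\frac32)$, the derivative of the first two components of $F_\infty$ with respect to $(x,y)$ is $-\frac12I$. By \eqref{eq:line}, the function $z=x+|y-1|$ therefore satisfies
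\[ \dot z\leq-\tfrac25z+Cm^{-1/2}\exp(-\theta/3),\qquad|\dot w|\leq Cz+Cm^{-1/2}\exp(-\theta/3) \]
as long as $\xi$ is near this point. For large $\theta_0$, and then large $m$, the solution thus stays there for all $\theta\geq\theta_0$, and \eqref{eq:xi} follows.

Evaluate $\Lambda$ at $(\xi,f(\xi)+e)$ and define
\[ \widetilde e(\theta)=-\frac12\int_\theta^\infty\exp\Big({-\frac12\int_\theta^{\theta'}\Lambda}\Big)\big((\Lambda-S)f-2\dot f\big)\,d\theta' . \]
Then $\widetilde p=f+\widetilde e$ solves $2\dot{\widetilde p}=\Lambda\widetilde p-Sf$. By \eqref{eq:xi}, the functions $f_i-f_3$ and their derivatives are $O(\exp(\theta/4))$. Likewise $f_2,f_3,f_4$ and their derivatives are $O(\exp(-\theta/3))$. We have $\Lambda\geq cm$ and $|\Lambda-S|\leq C$. So $\widetilde e$ satisfies the inequalities defining $\mathcal K$ with $C/m$ in place of $m^{-1/2}$. Thus $e\mapsto\widetilde e$ is a continuous self-map of $\mathcal K$ with equicontinuous image. By the Schauder--Tychonoff theorem it has a fixed point. This gives a solution of \eqref{eq:system} on $\IR$, from which we recover $x_3$ and $r$ by integration.

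\emph{Step 3: The two ends.} In this step constants may depend on $m$. As $\theta\to\infty$, the functions $x_2,x_3,x_4$ converge to positive limits, of which the first two agree. Since $p_1$ is close to $\frac12$, the function $x_1$ decays at an exponential rate close to $\frac12$. We normalize $r$ so that $r\to0$ at this end. If $\tr L-H$ were non-zero, then by \eqref{eq:H} it would grow at least like $\exp(cm\theta)$, because $NH\geq S$. But it is $O(x_1^{-1/2})$. So $\tr L=H$, and the metric is Ricci-flat.

For $i\geq2$ we have $L_i=O(\exp(-\theta/3))L_1$. The identity $(\tr L)^2-|L|^2=\sigma$ then gives $(\sqrt{x_1})'=\sqrt{x_1}L_1=1+O(\exp(-\theta/3))$. So $r\sim\sqrt{x_1}$ and $\exp(-\theta/3)=O(r^{5/4})$. It follows that $g_B$ differs from the smooth connection metric
\[ dr^2+r^2Q_1+x_3(0)(Q_2+Q_3)+x_4(0)Q_4 \]
by a tensor whose $i$-th derivatives are $O(r^{5/4-i})$ for $i\leq2$; for $i=2$ we use \eqref{eq:ODE}. So $g_B$ extends across the zero section as a weakly Ricci-flat $C^{1,1/4}$ metric. By elliptic regularity it is smooth in harmonic coordinates, as in \cite{DK}.

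As $\theta\to-\infty$, the function $r$ grows exponentially, and $L_i/L_3=1+O(r^{-\nu})$ for some $\nu\in(0,1)$. Integrating $(1/H)'=|L|^2/H^2$ gives $rL_i=1+O(r^{-\nu})$. So $x_i=r^2x_i^*\exp(u_i)$ with $u,\,r\partial_ru=O(r^{-\nu})$. The identity $H^2-|L|^2=\sigma$ shows that $\sum x_i^*Q_i=g_\Sigma$. Let $\overline u$ be the mean of the $u_i$ with weights $n_i$, and let $u^\circ=u-\overline u$. Up to terms that are quadratic in $(u,r\partial_ru)$, the equations read
\[ (r\partial_r)^2u^\circ+(n-2)r\partial_ru^\circ+\LL_\Sigma u^\circ=0,\qquad(r\partial_r)^2\overline u+r\partial_r\overline u=0 . \]
By Proposition \ref{Prop:link}, the negative characteristic exponents are $-\beta$, $-1$ and numbers below $3-n$. Since $2\beta>1$, repeated variation of constants gives \eqref{eq:AC}.

\emph{Step 4: Stability.} By Step 1 we have
\[ \sigma\geq c\Big(\frac{m^2}{x_1}+\frac{m^3}{x_3}\Big),\qquad|L|^2\leq\frac{C\sigma}m,\qquad\sum n_i\sigma_i^2\leq\frac{C\sigma^2}m . \]
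Choose a basis of $\IR^m=\IR\oplus\IR^k\oplus\IR^d$ adapted to the splitting, and give the first vector the index $0$. On a level set we use the orthonormal frame formed by multiples of the elementary skew-symmetric matrices. Sign changes of the basis vectors act isometrically. So a component of the intrinsic curvature tensor, or of $\nabla L$, vanishes unless each index occurs in it an even number of times.

There are thus $O(m^4)$ non-zero curvature components without the index $0$, each of size $O(1/x_3)$. There are $O(m^3)$ others, each of size $O(1/x_1)$. These sizes are uniform in $m$, because each component is computed on a totally geodesic orbit of $SO(4)$. In the same way, $|\nabla L|^2\leq C(m^3/x_3+m^2/x_1)|L|^2$. The radial curvatures of $g_B$ are $HL_i-\sigma_i-L_i^2$. With the Gauss and Codazzi equations, we find that the Hilbert--Schmidt norm of the curvature of $g_B$ satisfies
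\begin{equation}\label{eq:RmB}
|{\Rm}|\leq Cm^{-1/2}\sigma .
\end{equation}
On the other hand, $\Div(H\partial_r)=H^2-|L|^2=\sigma$ and $H^2\leq2\sigma$. Integration by parts gives $\int\sigma|h|^2\leq2\int H|h||\nabla h|$, and so $\int|\nabla h|^2\geq\frac18\int\sigma|h|^2$. For large $m$, this and \eqref{eq:RmB} imply \eqref{eq:Hardy}.
\end{proof}

\section{Liouville theorems}\label{sec:Liouville}
We now fix $m$ so large that the results above hold and $\frac12<\beta<b:=\frac{19}{20}$. From here on, all constants may depend on $m$. Let $\rho=(1+r^2)^{1/2}$ on $B$ and $\rho=r$ on $\CC$, and fix $\alpha\in(0,1)$. We denote by $C^{i,\alpha}_\gamma$ the scale-invariant H\"older space of tensors of size $O(\rho^\gamma)$.

On the cone we have $\LL=\nabla_r^2+\frac{n-1}r\nabla_r-r^{-2}\mathcal T$, where $\mathcal T$ is a self-adjoint elliptic operator over $\Sigma$. The spectrum of $\mathcal T$ on a general cone is described in \cite{KS}. We give a direct proof of what we need.

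\begin{Lemma}\label{Lem:modes}
The only non-positive eigenvalues of $\mathcal T$ are $-\beta(n-2-\beta)$ and $0$. They are simple, with eigentensors $\kappa$ and $g_\CC$.
\end{Lemma}

\begin{proof}
A non-positive eigenvalue yields a solution of $\LL h=0$ that is homogeneous of degree $\gamma\in\mathbb C$, with $1-\frac n2\leq\operatorname{Re}\gamma\leq0$. Recall that a non-zero homogeneous harmonic function or $1$-form has a real degree, which is $\geq0$ or $\leq2-n$. Both $\tr h$ and $\Div h$ are harmonic. So $\Div h=0$, and after subtracting a multiple of $g_\CC$ we have $\tr h=0$.

The field $X=r\partial_r$ satisfies $\nabla X=\operatorname{id}$ and lies in the kernel of the curvature tensor. So $\eta=h(X,\cdot)$ is harmonic and divergence-free, and $\eta(X)$ is a harmonic function of degree $\gamma+2$. By Proposition \ref{Prop:link}(a), this function is constant. It vanishes, because the flux of $\eta$ through $\{r=r_0\}$ does not depend on $r_0$. Thus $\eta=r^{\gamma+2}\eta_0$, where $\eta_0$ is a coclosed form on $\Sigma$ with Hodge eigenvalue $(\gamma+2)(\gamma+n-2)$.

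Suppose that $\eta\neq0$. Then $\gamma\in[-1,0]$. By Bochner's formula the eigenvalue is at least $2(n-2)$, with equality only for Killing forms. So $\gamma=0$, and $\eta$ is dual to a Killing field $K$. Then $h(K,\cdot)$ is divergence-free and has flux $r_0^n\int_\Sigma|\eta_0|^2$, a contradiction.

So $h=r^{\gamma+2}h_0$ for a TT tensor $h_0$ on $\Sigma$, and $\LL_\Sigma h_0=-\gamma(\gamma+n-2)h_0$. Now apply Proposition \ref{Prop:link}(c).
\end{proof}

In particular, the only indicial roots of $\LL$ in $[3-n,0]$ are $-\beta$ and $0$.

We use the following standard facts about $\LL$ and $\Delta$ on weighted spaces \cite{LM}. For a weight that is not an indicial root, these operators are invertible on $\CC$ and Fredholm on $B$. A solution of the homogeneous equation on $B$ of size $O(\rho^\gamma)$ is, up to terms of lower order, a homogeneous solution on $\CC$ whose degree is the largest indicial root $\leq\gamma$. If that leading term vanishes, then the same holds with the next root.

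\begin{Lemma}\label{Lem:parabolic}
Let $h$ be a solution of $\partial_th=\LL h$. Then $h=0$ in each of the following cases.
\begin{enumerate}
\item $h$ is defined on $B\times(-\infty,0]$ or $\CC\times(-\infty,0]$, and $|h|\leq C\rho^{-b}$.
\item $h$ is defined on $\CC\times[0,1]$, vanishes at $t=0$, and $|h|\leq C(1+r^{-b})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On $B$, interior estimates give $|\nabla^i\partial_t^jh|\leq C_{ij}\rho^{-b-i-2j}$. So if $j$ is large and $u=\partial_t^jh$, then $\|\rho u\|_{L^2}$ is bounded. By \eqref{eq:Hardy} and Cauchy--Schwarz, $\frac d{dt}\|u\|_{L^2}^2\leq-c\|u\|_{L^2}^4$. As the solution is ancient, $u=0$. So $h$ is a bounded polynomial in $t$, and hence static. There are no indicial roots in $[3-n,-b]$, so $h=O(\rho^{3-n})$. Now \eqref{eq:Hardy} shows that $h=0$.

On $\CC$, the component of $h$ along an eigentensor of $\mathcal T$ solves
\[ u_t=u_{rr}+\tfrac{n-1}ru_r-\mu r^{-2}u,\qquad\mu\geq-\beta(n-2-\beta). \]
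The function $r^{-b}$ is a strict supersolution. Suppose in case (a) that $u\neq0$. By rescaling, translating in time and passing to a limit, we may assume that $\sup r^b|u|$ is attained. This contradicts the maximum principle. In case (b), compare $\pm u$ with the supersolution $\eps(r^{-1}+r^{-\beta}(r^2+2nt))$ and let $\eps\to0$.
\end{proof}

\begin{Lemma}\label{Lem:elliptic}
The constant $c_0$ in \eqref{eq:AC} is non-zero. If $h\in C^{2,\alpha}_0$ solves the linearized equation $D{\Ric}(h)=0$ on $B$, then $h$ is the sum of a Lie derivative of $g_B$ and a constant multiple of $g_B$. On $\CC$, every such $h$ is a Lie derivative of $g_\CC$.
\end{Lemma}

\begin{proof}
Let $u(r)$ be the radial solution of $\Delta u=n$ on $B$, and put $h_*=\nabla^2u-g_B$. Then $\LL h_*=0$, and $h_*\neq0$ because $\nabla u$ vanishes along the zero section. By \eqref{eq:AC} we have $u'=r+O(1)$ and $h_*=O(\rho^{-\beta})$. If $c_0=0$, then even $h_*=O(\rho^{-1})$, which contradicts Lemma \ref{Lem:parabolic}.

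Let $\nu>0$ be small. On $B$ we can solve $\Delta X=\Div h-\frac12d\tr h$ with $X\in C^{3,\alpha}_{1+\nu}$. Indeed, the cokernel consists of decaying harmonic $1$-forms, and these vanish by the maximum principle. Then $h'=h-L_Xg_B$ is in Bianchi gauge. So $\LL h'=0$ and $h'=O(\rho^\nu)$. By Lemmas \ref{Lem:modes} and \ref{Lem:parabolic}, the space of such solutions has dimension at most two. It is therefore spanned by $g_B$ and $\nabla^2u=\frac12L_{\nabla u}g_B$.

On $\CC$, split the right-hand side into parts supported in $\{r\leq2\}$ and $\{r\geq1\}$, and solve with the weights $1-\nu$ and $1+\nu$. Then $|h'|\leq C(r^{-\nu}+r^\nu)$. By Lemma \ref{Lem:modes}, $h'$ is a multiple of $g_\CC=\frac12L_{r\partial_r}g_\CC$.
\end{proof}

We replace $\kappa$ by $c_0\kappa$, so that $c_0=1$.

\section{A rigidity estimate}\label{sec:rigidity}
For a complete Riemannian manifold $(B',g)$ define the curvature radius
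\[ \varrho_g(x)=\inf_y\big(|{\Rm}|^{-1/2}(y)+d(x,y)\big). \]
It is $1$-Lipschitz, and $|{\Rm}|\leq\varrho_g^{-2}$. Put
\[ \DD(g)=\inf_{a,\Phi}\|a^{-2}\Phi^*g-g_B\|_{C_0^{2,\alpha}},\qquad\RR(g)=\sup\big(\varrho_g^2|{\Ric}|+\varrho_g^3|\nabla{\Ric}|\big). \]
The infimum is taken over all $a>0$ and all $C^{3,\alpha}$ diffeomorphisms $\Phi:B\to B'$. We call such a pair $(a,\Phi)$ a \emph{chart}, and we call the norm above its \emph{error}.

The link $\Sigma$ is locally homogeneous and not a space form. So $|{\Rm}|=cr^{-2}$ on $\CC$, with $c>0$. This has two consequences. First, in any chart with small error,
\begin{equation}\label{eq:rho}
C^{-1}a\rho\leq\varrho_g\circ\Phi\leq Ca\rho .
\end{equation}
Second, every Killing field on an annulus $A\subset\CC$ preserves $r$, and so belongs to the Killing algebra $\mathfrak k$ of $\Sigma$. Korn's inequality therefore takes the form
\begin{equation}\label{eq:Korn}
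\inf_{K\in\mathfrak k}\|Y-K\|_{C^{i+1,\alpha}(A)}\leq C\|L_Yg_\CC\|_{C^{i,\alpha}(A)},\qquad i=1,2 .
\end{equation}
By Proposition \ref{Prop:link}(b), the elements of $\mathfrak k$ extend to Killing fields of $B$ that preserve $r$. Hence \eqref{eq:Korn} also holds for $g_B$, uniformly on all distant annuli of a fixed ratio, after rescaling them to unit size.

\begin{Proposition}\label{Prop:rigid}
There are constants $\eps_0>0$ and $C<\infty$ such that $\DD(g)\leq\eps_0$ implies $\DD(g)\leq C\RR(g)$.
\end{Proposition}

\begin{proof}
Otherwise there are metrics $g_i=g_B+\eps_ih_i$ with
\[ \|h_i\|_{C_0^{2,\alpha}}\leq C,\qquad\eps_i\to0,\qquad\DD(g_i)\geq\tfrac12\eps_i,\qquad\RR(g_i)=o(\eps_i). \]
A subsequence of $h_i$ converges in $C^2_{loc}$ to a solution $h\in C_0^{2,\alpha}$ of the linearized equation. By Lemma \ref{Lem:elliptic}, after multiplying $g_i$ by constants $1+O(\eps_i)$, we may assume that $h$ is a Lie derivative. We will show that $\DD(g_i)=o(\eps_i)$.

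Fix a large $r_0$, and cover $B$ by $U_0=\{r<8r_0\}$ and $U_j=\{2^jr_0<r<2^{j+3}r_0\}$, $j\geq1$. All norms on $U_j$ are taken after rescaling by $2^{-j}$.

\emph{Local charts.} We claim that for large $i$ there are embeddings $\phi_{ij}:U_j\to B$, within $\eps_i^{2/3}$ of the inclusion in $C^{3,\alpha}$, such that
\begin{equation}\label{eq:local}
\sup_j\|\phi_{ij}^*g_i-g_B\|_{C^{2,\alpha}(U_j)}=o(\eps_i).
\end{equation}
It suffices to find these maps along a subsequence of an arbitrary sequence $j=j(i)$. We may assume that $j$ is constant or that $j\to\infty$. Then the rescalings of $g_B$ converge to a metric $\overline g$ on $B$ or $\CC$. The rescalings of $h_i$ subconverge to a Lie derivative of $\overline g$. In the first case this holds by our normalization, and in the second by Lemma \ref{Lem:elliptic}.

Let $\Omega$ be a smooth compact domain whose interior contains the closure of the rescaled $U_j$. The Dirichlet Laplacian on vector fields over $\Omega$ is invertible. So the implicit function theorem gives harmonic maps $\psi_i:(\Omega,g_i)\to(\Omega,g_B)$ that are $O(\eps_i)$-close to the identity in $C^{3,\alpha}$. Write $(\psi_i)_*g_i=g_B+\eps_ih_i'$. The tensors $h_i'$ are bounded in $C^{2,\alpha}$ and subconverge in $C^2$ to a Lie derivative $L_X\overline g$. The DeTurck vector field of $(\psi_i)_*g_i$ vanishes, so $\LL h_i'\to0$ in $C^\alpha$. By interior Schauder estimates, $X$ is smooth and the convergence holds in $C^{2,\alpha}$ near $\overline U_j$. Composing $\psi_i^{-1}$ with the flow of $X$ for time $-\eps_i$ gives $\phi_{ij}$.

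\emph{Gluing.} On $A_j=\{3\cdot2^jr_0<r<5\cdot2^jr_0\}$ write $\phi_{ij}^{-1}\circ\phi_{i,j+1}=\exp Y$, where $Y=O(\eps_i^{2/3})$. By \eqref{eq:local} we have $L_Yg_B=o(\eps_i)$ in $C^{2,\alpha}$. By \eqref{eq:Korn}, the transition map is therefore $o(\eps_i)$-close in $C^{3,\alpha}$, uniformly in $j$, to an isometry of $B$ that preserves $r$.

Precomposing with such isometries does not affect \eqref{eq:local}. So we can arrange inductively that all transition maps are $o(\eps_i)$-close to the identity. Interpolating on the disjoint annuli $A_j$ gives a local diffeomorphism $\Phi_i:B\to B$ with $\Phi_i^*g_i-g_B=o(\eps_i)$ in $C_0^{2,\alpha}$. This map changes $\rho$ by a factor close to $1$ and is injective on $\{r<2r_0\}$. So it is a covering map with one sheet. Hence $\DD(g_i)=o(\eps_i)$, a contradiction.
\end{proof}

\section{Weighted Ricci curvature bound}\label{sec:Ric}
For $a>0$ let $g^a=a^2g_B$. When we use this metric, $r$ denotes its distance from the zero section. Thus
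\begin{equation}\label{eq:ga}
g^a=g_\CC+a^\beta r^{-\beta}\kappa+O(a/r)\qquad\text{on }\{r\geq a\}.
\end{equation}
For any function $v(r,t)$, the tensor $vr^{-\beta}\kappa$ on $\CC$ is TT. It solves $\partial_th=\LL h$ if and only if
\begin{equation}\label{eq:v}
v_t=v_{rr}+\frac{n-1-2\beta}rv_r .
\end{equation}
Let $v$ be the bounded solution, regular at $r=0$, with initial value $v_0\in C_c^\infty([0,3))$. Then $v(0,1)$ is a positive multiple of $\int_0^\infty v_0\exp(-r^2/4)r^{n-1-2\beta}dr$. So we can fix $v_0$ such that
\begin{equation}\label{eq:sign}
v_0=1\ \text{ on }[0,1],\qquad v(0,1)<0 .
\end{equation}

Let $M$ be any closed connected manifold that contains the unit disk bundle of $B$ as a smooth domain. To obtain a simply connected example, take the double of the disk bundle, which is orientable, and perform surgery on circles in the second half. On the complement $M'$ of the disk bundle, fix a metric $g'$ which, near the boundary, is isometric to a neighborhood of $\{r=1\}$ in $\{r\geq1\}\subset\CC$.

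For small $\delta>0$ put $a_0=\delta^{1/\beta}$, and note that $a_0=o(\delta)$. Define a metric $\overline g_\delta$ on $M$ by gluing $(M',\delta^{-2}g')$ to the region $\{r\leq\delta^{-1}\}\subset B$, equipped with the metric
\[ g_\CC+v_0(r)(g^{a_0}-g_\CC). \]
This metric equals $g^{a_0}$ on $\{r\leq1\}$.

Let $(g_t)_{t\in[0,T)}$ be a maximal Ricci flow on $M$, and write $\varrho(\cdot,t)=\min\{\varrho_{g_t},1\}$. Fix a cutoff function $\chi(r)$ with $\chi=1$ for $r\leq4$ and $\chi=0$ for $r\geq5$, and consider the metrics
\[ \widehat g_t=\chi g_t+(1-\chi)g^{a_0}\qquad\text{on }B . \]
If $g_0=\overline g_\delta$, then at time $0$ the function $\varrho$ is comparable to $\min\{r+a_0,1\}$, it equals $1$ on $M'$, and
\begin{equation}\label{eq:initial}
|\nabla^j{\Rm}|\leq C\varrho^{-2-j},\qquad|\nabla^j{\Ric}|\leq C\delta\quad(j\leq8),\qquad\DD(\widehat g_0)\leq C\delta .
\end{equation}
Here and below, constants are independent of $\delta$. Let $\UU_\delta$ be a $C^{10}$-open neighborhood of $\overline g_\delta$ of radius at most $\delta^2$, so small that these properties hold for all $g_0\in\UU_\delta$.

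\begin{Proposition}\label{Prop:Ric}
There is a constant $C<\infty$ such that for small $\delta$, all $g_0\in\UU_\delta$ and all $t\in[0,1]\cap[0,T)$,
\[ |\nabla^j{\Ric}|\leq C\delta\varrho^{-b-j}\quad(j\leq4),\qquad|\partial_t\varrho^b|\leq C\delta,\qquad\DD(\widehat g_t)\leq C\delta . \]
\end{Proposition}

\begin{proof}
The metrics $\widehat g_t$ vary smoothly, and only on a compact set. So $\DD(\widehat g_t)$ is continuous as long as it is small. By a continuity argument, it suffices to prove the bounds on an interval $[0,t^*]$ on which
\begin{equation}\label{eq:boot}
|\nabla^j{\Ric}|\leq\sqrt\delta\,\varrho^{-b-j}\quad(j\leq4),\qquad\DD(\widehat g_t)\leq\sqrt\delta .
\end{equation}

\emph{Step 1: The curvature radius changes slowly.} Suppose that $\varrho(x,t)<1$, and let $y$ realize the infimum in its definition. Then $\varrho(y,t)=|{\Rm}|^{-1/2}(y,t)$, and $\varrho$ increases with unit speed along a minimizing geodesic from $y$ to $x$. By \eqref{eq:boot} and since $b<1$, the time derivative of the length of this geodesic is at most $C\sqrt\delta\varrho^{1-b}(x,t)$ in absolute value. The same bound holds for $\partial_t|{\Rm}|^{-1/2}(y,t)$, because
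\[ \big|\partial_t|{\Rm}|\big|\leq C\big(|\nabla^2{\Ric}|+|{\Rm}||{\Ric}|\big). \]
So, in the Lipschitz sense,
\begin{equation}\label{eq:slow}
|\partial_t\varrho^b|\leq C\sqrt\delta .
\end{equation}
In particular, $\varrho\geq c$ outside $\{r<1\}$. On $\{1\leq r\leq5\}$ the metrics $g_t$ stay $C^4$-close to $g_\CC$. Hence $\varrho$ and $\varrho_{\widehat g_t}$ are comparable on $\{r\leq5\}$.

\emph{Step 2: The bound on $|{\Ric}|$.} We claim that there is a constant $A$ such that $e^{-At}\varrho^b|{\Ric}|\leq A\delta$ for small $\delta$. If not, there are flows with $\delta_i\to0$ that violate this bound for constants $A_i\to\infty$. Let $(x_i,t_i)$ be a maximum point of $e^{-A_it}\varrho^b|{\Ric}|$, and put $\varrho_i=\varrho(x_i,t_i)$. Rescale the flow parabolically by $\varrho_i^{-1}$, so that $t_i$ becomes the time $\tau=0$. Let $h_i$ be the constant multiple of the Ricci tensor for which $|h_i|(x_i,0)=1$. Then
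\begin{equation}\label{eq:hi}
|h_i|\leq\exp(A_i\varrho_i^2\tau)(\varrho/\varrho_i)^{-b}.
\end{equation}
At the initial time $\tau_i=-t_i/\varrho_i^2$ we have $|h_i|\leq CA_i^{-1}(\varrho/\varrho_i)^{-b}$, by \eqref{eq:initial}.

By \eqref{eq:slow}, the rescaled curvature and $|h_i|$ are bounded on a backward parabolic neighborhood of $(x_i,0)$ of fixed size, truncated at $\tau_i$. There $(\partial_\tau-\Delta)|h_i|\leq C|h_i|$. Suppose that $|h_i|\leq\eta$ on this neighborhood at some time $\tau<0$. The maximum principle, with a barrier that is quadratic in the distance to $x_i$, then gives
\begin{equation}\label{eq:barrier}
|h_i|(x_i,0)\leq C(\eta+|\tau|).
\end{equation}
This rules out subsequences with $\tau_i\to0$ or $A_i\varrho_i^2\to\infty$. So we may assume that $\varrho_i\to0$ and $\tau_i\to\tau_\infty\in[-\infty,0)$.

In particular, $x_i\in\{r<1\}$, and its rescaled distance from the boundary of this set tends to infinity. Choose charts $(a_i,\Phi_i)$ for $\widehat g_{t_i}$ with error at most $2\sqrt{\delta_i}$. By \eqref{eq:rho}, in these charts the rescaled metrics at $\tau=0$ subconverge in $C^2_{loc}$. The limit is a multiple of $g_B$ if $\varrho_i/a_i$ is bounded, and it is $g_\CC$ if $\varrho_i/a_i\to\infty$. By \eqref{eq:boot} and \eqref{eq:slow}, the metrics converge to the same limit on all bounded time intervals, and $\varrho/\varrho_i$ remains comparable to $\rho$.

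By \eqref{eq:hi} and interior estimates, $h_i$ subconverges on $(\tau_\infty,0]$ to a non-zero solution of $\partial_\tau h=\LL h$ with $|h|\leq C\rho^{-b}$. If $\tau_\infty$ is finite, then the argument for \eqref{eq:barrier} shows that $h\to0$ locally uniformly as $\tau\searrow\tau_\infty$. In this case we extend $h$ by zero. In both cases we contradict Lemma \ref{Lem:parabolic}(a). So $|{\Ric}|\leq C\delta\varrho^{-b}$.

\emph{Step 3: The remaining bounds.} By \eqref{eq:slow} and \eqref{eq:initial}, Shi's local estimates apply at scale $\varrho$, up to the initial time. Local estimates for the linear equation satisfied by $\Ric$ then give $|\nabla^j{\Ric}|\leq C\delta\varrho^{-b-j}$ for $j\leq4$. Repeating Step 1, we get $|\partial_t\varrho^b|\leq C\delta$. On $\{4\leq r\leq5\}$ we now have $g_t-g^{a_0}=O(\delta)$ in $C^4$. Hence $\RR(\widehat g_t)\leq C\delta$, and Proposition \ref{Prop:rigid} gives $\DD(\widehat g_t)\leq C\delta$.
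\end{proof}

\section{Proof of Theorem \ref{Thm:main}}\label{sec:proof}
We first show that the sign change in \eqref{eq:sign} forces a singularity.

\begin{Lemma}\label{Lem:sing}
If $\delta$ is small and $g_0\in\UU_\delta$, then $T\leq1$.
\end{Lemma}

\begin{proof}
Suppose that there are $\delta_i\to0$ and flows $(g_{i,t})_{t\in[0,1]}$ with $g_{i,0}\in\UU_{\delta_i}$. Every compact subset of $\CC$ is a subset of $M$ for large $i$. By \eqref{eq:ga} we have $\delta_i^{-1}(g_{i,0}-g_\CC)\to v_0r^{-\beta}\kappa$ there. By Proposition \ref{Prop:Ric}, the tensors $-2\delta_i^{-1}\Ric$ subconverge on $\CC\times[0,1]$ to a solution of $\partial_th=\LL h$. This solution satisfies $|h|\leq C(1+r^{-b})$ and has the initial value $\LL(v_0r^{-\beta}\kappa)$. By Lemma \ref{Lem:parabolic}(b), it equals $v_tr^{-\beta}\kappa$. Integrating in time, we find
\begin{equation}\label{eq:outer}
g_{i,1}=g_\CC+\delta_iv(r,1)r^{-\beta}\kappa+o(\delta_i)\qquad\text{in }C^3_{loc}(\CC).
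\end{equation}

On the other hand, Proposition \ref{Prop:Ric} gives charts with
\begin{equation}\label{eq:inner}
\Phi_i^*\widehat g_{i,1}=g^{a_i}+O(\delta_i)
\end{equation}
in the scale-invariant $C^{2,\alpha}$-norm. Since $|\varrho^b(\cdot,1)-\varrho^b(\cdot,0)|\leq C\delta_i$, it follows from \eqref{eq:rho} that $a_i\to0$. It also follows that $\Phi_i$ and $\Phi_i^{-1}$ map each compact subset of $\CC$ into a fixed compact subset. So $\Phi_i$ subconverges in $C^3_{loc}$ to an isometry of $\CC$, which is induced by an isometry $\iota$ of $\Sigma$.

Fix a small $r_1>0$ and let $A=\{r_1<r<2r_1\}$. Choose isometries $\iota_i\to\iota$ such that $\Phi_i\circ\iota_i^{-1}=\exp Y_i$ on $A$, with $Y_i$ orthogonal to $\mathfrak k$ in $L^2(A)$. Recall that $\iota_i$ preserves $\kappa$. Combining \eqref{eq:ga}, \eqref{eq:outer} and \eqref{eq:inner}, we obtain in $C^{1,\alpha}(A)$
\[ L_{Y_i}g_\CC+\big(\delta_iv(r,1)-a_i^\beta\big)r^{-\beta}\kappa=O(\delta_i)+o\big(\delta_i+a_i^\beta+\|Y_i\|_{C^{2,\alpha}}\big). \]
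The term $O(\delta_i)$ is bounded pointwise by $C\delta_i$, where $C$ is independent of $r_1$. By \eqref{eq:Korn}, $\|Y_i\|_{C^{2,\alpha}}=O(\delta_i+a_i^\beta)$.

Now integrate against $\zeta(r)\kappa$, where $\zeta\geq0$ is a non-zero function with compact support in $A$. This tensor is divergence-free, so the Lie derivative drops out. We get
\[ a_i^\beta\leq\delta_i\Big(\sup_Av(\cdot,1)+Cr_1^\beta\Big)+o(\delta_i+a_i^\beta). \]
By \eqref{eq:sign}, the bracket is negative if $r_1$ is small. This contradicts $a_i>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Fix a small $\delta$, and assume first that $g_0\in\UU_\delta$. By Lemma \ref{Lem:sing} we have $T\leq1$, so Proposition \ref{Prop:Ric} holds on all of $[0,T)$. From now on, constants may depend on the flow.

Let $K(x,t;y,t')$ be the heat kernel of the flow, and put $\tau=t-t'$. We have $\int_MK\,dg_{t'}(y)=1$. On any closed Ricci flow on a finite time interval we also have $K\leq C\tau^{-n/2}$; see \cite{QZh} or \cite[Theorem 7.1]{Bam20}. By \eqref{eq:rho}, the set $\{\varrho(\cdot,t')\leq\lambda\}$ has volume at most $C\lambda^n$ for every $\lambda>0$. Hence
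\[ \int_MK\varrho^{-2b}\,dg_{t'}\leq\tau^{-b}+C\tau^{-n/2}\int_{\{\varrho\leq\sqrt\tau\}}\varrho^{-2b}\,dg_{t'}\leq C\tau^{-b}. \]
We insert this into Duhamel's formula for the scalar curvature, which is used in the opposite direction in \cite[Lemma 3.1]{BZ2}. This gives
\[ |R(x,t)|\leq\max_M|R(\cdot,0)|+2\int_0^t\!\!\int_MK|{\Ric}|^2\,dg_{t'}\,dt'\leq C+C\int_0^1\tau^{-b}\,d\tau . \]
Since $b<1$, the scalar curvature is bounded.

The curvature is unbounded as $t\nearrow T$, and $\min_M\varrho=(\max_M|{\Rm}|)^{-1/2}$ whenever this number is less than $1$. As $\varrho^b$ is Lipschitz in time, it follows that $\min_M\varrho^b\leq C(T-t)$. This is the asserted rate, because $2/b=40/19$.

Next, consider rescalings at points of maximal curvature. By Shi's estimates and Proposition \ref{Prop:Ric}, they subconverge smoothly to a complete Ricci-flat manifold. The charts subconverge as well, so the limit satisfies $\DD\leq\eps_0$. By Proposition \ref{Prop:rigid} it has $\DD=0$. So it is isometric to a rescaling of $(B,g_B)$.

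It remains to pass to the $C^0$-topology. Let $(\overline g_t)$ be the Ricci flow starting from $\overline g_\delta$, and fix a small $t_0>0$ with $\overline g_{t_0}\in\UU_\delta$. We use the $C^0$-stability of the Ricci--DeTurck flow \cite{Sim,CW}: if smooth metrics converge to $\overline g_\delta$ in $C^0$, then their Ricci--DeTurck flows with background $(\overline g_t)$ eventually exist on $[0,t_0]$, and they converge smoothly to $\overline g_{t_0}$ at time $t_0$. So there is a $C^0$-open neighborhood $\UU$ of $\overline g_\delta$ such that, for every $g_0\in\UU$, the metric $g_{t_0}$ is isometric to a metric in $\UU_\delta$. We apply the conclusions above to the flow from time $t_0$ on.
\end{proof}

\section{Proof of Corollary \ref{Cor:dist}}
\begin{proof}[Proof of Corollary \ref{Cor:dist}]
We may assume that $g_0\in\UU_\delta$. By Proposition \ref{Prop:Ric}, the functions $\varrho(\cdot,t)$ converge uniformly as $t\nearrow T$. Let $Z\subset\{r<1\}$ be the zero set of the limit. It is compact and non-empty. Away from $Z$ the curvature is locally bounded, so $g_t$ converges smoothly there. By \eqref{eq:rho}, the set $\{\varrho(\cdot,t)\leq\lambda\}$ has diameter at most $C\lambda$ for small $\lambda$. So $d_T=0$ on $Z\times Z$.

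Suppose that $Z$ is a single point. Then it has a contractible neighborhood in $\{r<1\}\subset B$. For $t$ close to $T$, this neighborhood contains the image of the zero section under a chart $\Phi:B\to B$ for $\widehat g_t$, again by \eqref{eq:rho}. But the zero section is a closed manifold onto which $B$ retracts, so its inclusion is not null-homotopic. This is a contradiction.
\end{proof}

\begin{thebibliography}{Bam20}

\bibitem[Bam18]{Bam18} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).

\bibitem[Bam20]{Bam20} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[BZ1]{BZ1} R. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, arXiv:1501.01291.

\bibitem[BZ2]{BZ2} R. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature --- Part II}, arXiv:1506.03154.

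\bibitem[Bes]{Bes} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[B\"oh]{Boh} C. B\"ohm, \emph{Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France 127 (1999).

\bibitem[BK]{BK} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[BD]{BD} R. Buzano and G. Di Matteo, \emph{A local singularity analysis for the Ricci flow and its applications to Ricci flows with bounded scalar curvature --- Part II}, arXiv:2606.12379.

\bibitem[CW]{CW} J.-B. Cai and B. Wang, \emph{The Ricci--DeTurck flow on complete manifolds}, arXiv:2603.22834.

\bibitem[CT]{CT} J. Cheeger and G. Tian, \emph{On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay}, Invent. Math. 118 (1994).

\bibitem[DZ]{DZ} J. D'Atri and W. Ziller, \emph{Naturally reductive metrics and Einstein metrics on compact Lie groups}, Mem. Amer. Math. Soc. 18 (1979).

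\bibitem[DK]{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem[EMT]{EMT} J. Enders, R. M\"uller and P. Topping, \emph{On Type I singularities in Ricci flow}, Comm. Anal. Geom. 19 (2011).

\bibitem[GIN]{GIN} T. Ghoul, S. Ibrahim and V. T. Nguyen, \emph{On the stability of type II blowup for the 1-corotational energy-supercritical harmonic heat flow}, Anal. PDE 12 (2019).

\bibitem[Jen]{Jen} G. Jensen, \emph{Einstein metrics on principal fibre bundles}, J. Differential Geom. 8 (1973).

\bibitem[KS]{KS} K. Kr\"oncke and \'A. Szab\'o, \emph{Optimal coordinates for Ricci-flat conifolds}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem[LM]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).

\bibitem[NRS]{NRS} G. Nebe, E. Rains and N. Sloane, \emph{The invariants of the Clifford groups}, Des. Codes Cryptogr. 24 (2001); arXiv:math/0001038.

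\bibitem[OA1]{OA1} OpenAI, \emph{A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint, September 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint, September 2026, github.com/openai/math.

\bibitem[Per]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Sch]{Sch} P. Schwahn, \emph{The Lichnerowicz Laplacian on normal homogeneous spaces}, arXiv:2304.10607.

\bibitem[\v{S}e\v{s}]{Ses} N. \v{S}e\v{s}um, \emph{Curvature tensor under the Ricci flow}, Amer. J. Math. 127 (2005).

\bibitem[Sim]{Sim} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\bibitem[Sto19]{Sto19} M. Stolarski, \emph{Curvature blow-up in doubly-warped product metrics evolving by Ricci flow}, arXiv:1905.00087.

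\bibitem[Sto23]{Sto23} M. Stolarski, \emph{Existence of mean curvature flow singularities with bounded mean curvature}, Duke Math. J. 172 (2023).

\bibitem[Vel]{Vel} J. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa 21 (1994).

\bibitem[Wan]{Wan} B. Wang, \emph{On the conditions to extend Ricci flow (II)}, Int. Math. Res. Not. (2012).

\bibitem[QZh]{QZh} Q. S. Zhang, \emph{Bounds on volume growth of geodesic balls under Ricci flow}, Math. Res. Lett. 19 (2012).

\bibitem[ZZh]{ZZh} Z. Zhang, \emph{Scalar curvature behavior for finite-time singularity of K\"ahler--Ricci flow}, Michigan Math. J. 59 (2010).

\end{thebibliography}

\end{document}
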